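\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{notation}[prop]{Notation}
\numberwithin{equation}{section}
\newenvironment{pf}{\begin{trivlist}\item[]{\sc Proof.}}{\nolinebreak $\Box$ \end{trivlist}}

\newcommand{\bbC}{\mathbb C}\newcommand{\bbQ}{\mathbb Q}\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}\newcommand{\bbT}{\mathbb T}\newcommand{\bbS}{\mathbb S}
\newcommand{\bbE}{\mathbb E}\newcommand{\bbG}{\mathbb G}\newcommand{\kk}{\Bbbk}
\newcommand{\clD}{\mathcal D}\newcommand{\clE}{\mathcal E}\newcommand{\clF}{\mathcal F}
\newcommand{\clG}{\mathcal G}\newcommand{\clH}{\mathcal H}\newcommand{\clL}{\mathcal L}
\newcommand{\clO}{\mathcal O}\newcommand{\clP}{\mathcal P}\newcommand{\clQ}{\mathcal Q}
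\newcommand{\clS}{\mathcal S}\newcommand{\clW}{\mathcal W}\newcommand{\clX}{\mathcal X}
\newcommand{\clY}{\mathcal Y}\newcommand{\clZ}{\mathcal Z}\newcommand{\sfD}{\mathsf D}
\DeclareMathOperator{\At}{At}\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Bl}{Bl}

\begin{document}
\title[Genus one fibrations and their dual gerbes]{Quantum cohomology of genus one fibrations\\ and their dual gerbes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth complex projective variety of positive geometric genus with a genus one fibration of prime power index. Let $\clG$ be the corresponding gerbe over the Jacobian fibration. We prove that the principal factor of the quantum connection of $X$ is a non-archimedean analytic continuation of a factor of the quantum connection of $\clG$. This is Donagi-Pantev duality for genus $0$ Gromov-Witten theory. No assumption is made on the dimension or on the singular fibers.
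\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $X\to B$ be a morphism of smooth complex projective varieties whose generic fiber $C$ is a curve of genus one, and let $N$ be the degree of a multisection. Let $X^{(j)}$ be a smooth projective model of $\Pic^jC$, so that $J=X^{(0)}$ is the Jacobian fibration. The obstruction to the existence of a Poincar\'e bundle is a Brauer class $\alpha$ on $J$. It comes from a $\mu_N$-banded gerbe $\clG\to J$.\footnote{If $\alpha$ is ramified, $J$ is to be replaced by an orbifold model.} The aim of this paper is to compare the Gromov-Witten theories of $\clG$ and $X$.

The decomposition conjecture of \cite{HHPSA} was proved for banded gerbes over varieties by Andreini, Jiang and Tseng \cite{AJT}, and over stacks by Tang and Tseng \cite{TT}. It splits the Gromov-Witten theory of $\clG$ into the theories of $J$ twisted by the classes $j\alpha$, $j\in\bbZ/N$. It does not say what these twisted theories are. For derived categories the answer is known. Under hypotheses on the singular fibers, $D^b(J,j\alpha)\simeq D^b(X^{(j)})$ by work of C\u{a}ld\u{a}raru \cite{Cal} and Donagi-Pantev \cite{DP}. One therefore expects a second decomposition
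\begin{equation}\label{second}
\clG\ \sim\ \coprod_{j\in\bbZ/N}X^{(j)},
\end{equation}
valid after analytic continuation, in which the right-hand side is untwisted and its components are in general not birational to $J$. For Calabi-Yau threefolds this is part of the picture proposed by Schimannek \cite{Sch}, where the dual geometries sit at the cusps of the modular curve $X_1(N)$. See also \cite{CDHPS}, \cite{KSS}, \cite{KKSS}. The evidence for it comes from mirror symmetry for explicit projective models with $N\le5$.

We prove (\ref{second}) in genus $0$ when $N$ is a prime power and $h^{n,0}(X)>0$, where $n=\dim X$ (Theorem \ref{main}). The statement concerns the principal factor of each quantum connection, that is, the factor containing $H^{n,0}$. This is the whole quantum connection when the canonical class is nef. In particular, two genus one fibered Calabi-Yau manifolds of prime power index with derived equivalent generic fibers have the same quantum connection up to analytic continuation (Corollary \ref{nef}). For $N=5$ this last statement can also be deduced from the $\mathbb L$-equivalence of Shinder and Zhang \cite{SZ} together with \cite{KKPY}.

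Our result falls short of the full prediction in three respects. We treat only genus $0$. Analytic continuation is meant in the non-archimedean sense of Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY}, which needs no convergence hypothesis, and we do not compute the resulting change of variables. Finally, when $N$ is not a prime power we obtain only linear relations among the dual theories (Theorem \ref{siegel}).

The proof has three steps. We first show that for a $\bbC^*$-action on a smooth projective Deligne-Mumford stack, the factors of the quantum connections of the fixed components cancel when each is counted with the sum of its normal weights (Theorem \ref{weight}). The tools are those of Iritani's proof of the blowup formula \cite{Iri2}, see also \cite{IK}, \cite{GYY}. We replace the Fourier analysis used there by the logarithm of the shift operator, and this makes it easy to allow stacks. Next we use a flop of stacks to find the twisted theories of $J$ inside the quantum cohomology of an ordinary variety, built from a Severi-Brauer bundle and the involution $-1$ (Proposition \ref{unitary}). Last, the wall-crossing of Bertram and Thaddeus \cite{Ber}, \cite{Th} expresses the same variety through the symmetric powers of $C$ (Proposition \ref{pairs}). The resulting relation is the divisor of a Siegel unit, and the theorem follows from the signs of its coefficients.

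\subsection*{Conventions}
We work over $\bbC$. A {\em stack} is a smooth proper Deligne-Mumford quotient stack with projective coarse moduli space. (The Picard stacks of Section \ref{curves} are the only exception.) An {\em orbifold} is a connected stack with trivial generic stabilizer. An {\em orbifold model} of a variety is an orbifold birational to it. A Severi-Brauer bundle has {\em degree} $r$ if its fibers are $\bbP^{r-1}$.

We denote by $\kk$ the completion of the field of Puiseux series in a variable $y$ over $\bbC$. A {\em manifold} is a smooth rigid analytic space over $\kk$, and its points are its $\kk$-points. We write $B_m$ for the Bernoulli polynomials. For $a\in\bbZ/N$, the number $B_2(a/N)$ is computed with $0\le a<N$.

\section{Orbifold quantum cohomology}
In this section we fix the meaning of analytic continuation and recall the decomposition theorem for gerbes. The language is a variant of that of \cite{KKPY} and \cite{HYZZ}.

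\subsection{F-bundles and atoms}
\begin{defn}
An {\em F-bundle} on a manifold $M$ is a graded locally free $\clO_M[[z]]$-module $\clH=\bigoplus_{\ell\ge0}\clH^{(\ell)}$ of finite rank, with a flat connection $\nabla$ on $\clH[z^{-1}]$ in the directions of $M$ and $z$. We require that $z\nabla_{z\partial_z}$ and $z\nabla_\xi$, for $\xi\in T_M$, preserve each $\clH^{(\ell)}$. The reduction of $z\nabla_\xi$ modulo $z$ is denoted by $C_\xi$, and $\xi\mapsto C_\xi$ is the {\em Higgs field}.
\end{defn}

\begin{defn}\label{cont}
{\em Analytic continuation} is the smallest equivalence relation on isomorphism classes of germs of F-bundles such that
\begin{enumerate}[(a)]
\item the germs of an F-bundle at two points of a connected manifold are equivalent;
\item a germ is equivalent to its pullback by a submersion.
\end{enumerate}
\end{defn}

Let $\clH$ be an F-bundle on a connected manifold $M$. The operators $C_\xi$ commute. Let $M^\circ$ be the complement of the nowhere dense analytic subset where the number of their joint eigenvalues drops. It is connected \cite{Con}, and the joint eigenvalues form a finite \'etale cover $\Sigma\to M^\circ$. By Lemma \ref{split} the generalized eigenspaces lift uniquely to a decomposition of the germ of $\clH$ at a point of $M^\circ$. The summands are called {\em blocks}.

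We {\em normalize} a block by subtracting from each of $z\nabla_\xi$ and $z\nabla_{z\partial_z}$ the scalar function which makes its reduction modulo $z$ traceless. By flatness this subtracts from $\nabla$ a form $d(u/z)$, so the result is an F-bundle. The normalized blocks glue to an F-bundle on $\Sigma$.

\begin{defn}
An {\em atom} is the class of a normalized block under analytic continuation. We denote by $\At(\clH)$ the sum of the atoms of all the blocks at a point of $M^\circ$, taken in the $\bbQ$-vector space with the atoms as basis. It does not depend on the point. We denote by $\At_n(\clH)$ the partial sum over the blocks with nonzero component of degree $n$.
\end{defn}

\subsection{The quantum connection}
Let $\clX$ be a connected stack and let $H(\clX)=H^*(I\clX,\bbC)$ be its Chen-Ruan cohomology. The {\em level} of a Hodge structure is the largest $|p-q|$ that occurs in it. Let $H^{(\ell)}(\clX)$ be the span of the simple rational Hodge substructures of level $\ell$. Thus $H^{(0)}(\clX)$ is spanned by the Hodge classes. Choose a homogeneous rational basis $\phi_i$ of $H^{(0)}(\clX)$ and put $\tau=\sum\tau^i\phi_i$.

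Let $N_1$ be the lattice of numerical classes of curves on the coarse moduli space. We define $M_\clX$ to be the manifold of pairs $(Q,\tau)$ with $Q\in\Hom(N_1,\kk^*)$ such that
\[
-\log|Q|\text{ is ample},\qquad |\tau^i|<1\ \text{ if }\deg\phi_i\le2,\qquad|\tau^i|\le1\ \text{ if }\deg\phi_i>2 .
\]
It is connected. The big quantum product $\star$ of \cite{AGV} converges on $M_\clX$. Indeed its coefficients have norm at most $1$, and by the dimension axiom it is polynomial in the last group of variables at each order in the others.

The {\em quantum connection} $\clQ(\clX)$ is the F-bundle $H(\clX)\otimes\clO_{M_\clX}[[z]]$ with
\[
\nabla_{\tau^i}=\partial_{\tau^i}+\frac{\phi_i\star}{z},\qquad
\nabla_{\xi Q\partial_Q}=\xi Q\partial_Q+\frac{\xi\star}{z},\qquad
\nabla_{z\partial_z}=z\partial_z-\frac{E\star}{z}+\Gr .
\]
Here $\xi$ is a divisor class, $E=c_1(\clX)+\sum(1-\frac12\deg\phi_i)\tau^i\phi_i$, and $\Gr=\frac12(\deg-\dim\clX)$. The grading is by level. It is preserved because virtual classes are algebraic. The image of the Higgs field is the algebra $(H^{(0)}(\clX),\star)$, so the Higgs field has constant rank. The same holds on each summand cut out by an idempotent of this algebra.

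We put $\At(\clX)=\At(\clQ(\clX))$, and add over the components if $\clX$ is disconnected. Note that $\At_n(\clX)=0$ when $H^{(n)}(\clX)=0$.

\subsection{Banded gerbes}
Let $\clG\to\clY$ be a gerbe over an orbifold, banded by a finite abelian group $G$. The fundamental classes of the sectors indexed by $G$ span a copy of $\bbC[G]$ in $H(\clG)$. Let $e_\chi$ be the idempotent of a character $\chi$ of $G$. We use the decomposition theorem in the following form.

\begin{thm}[\cite{AJT}, \cite{TT}]\label{decomp}
The genus $0$ theory of $\clG$ is the direct sum of theories on the subspaces $e_\chi H(\clG)$. Up to a constant factor in the pairing, the theory on $e_\chi H(\clG)$ is that of $\clY$ twisted by the flat class $\chi_*[\clG]\in H^2(\clY,\bbC^*)$. In particular its quantum connection $\clQ(\clG,\chi)$ depends only on this class.
\end{thm}

If $\clY$ is a variety, the twist multiplies the invariants of degree $\beta\in H_2(\clY,\bbZ)$ by $\chi([\clG]\cap\beta)^{-1}$.

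\begin{lem}\label{principal}
Let $n=\dim\clY$ and assume $h^{n,0}(\clY)>0$. Then $\At_n(\clQ(\clG,\chi))$ is a single atom.
\end{lem}
\begin{pf}
The sectors not indexed by $G$ have dimension less than $n$. Hence $H^{(n)}(\clG)=\bbC[G]\otimes H^{(n)}(\clY)$. Consider an invariant with an insertion $\omega$ of type $(n,0)$. The coarse space of $\clY$ is not uniruled. So if the degree is nonzero, or if some insertion lies in a sector not indexed by $G$, the evaluation map at the marking of $\omega$ lands in a proper closed substack. The invariant then vanishes.

It follows that a Hodge class acts on $\omega$ through its component in $\bbC[G]$. The Taylor coefficients of the operators $\phi_i\star$ are morphisms of rational Hodge structures up to Tate twist, so the same is true on all of $H^{(n)}(\clG)$. Therefore $e_\chi H^{(n)}(\clG)$ lies in one block.
\end{pf}

\begin{notation}
We call this atom the {\em principal atom} and denote it by $A(\clG,\chi)$. For trivial $G$ we write $A(\clY)$.
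\end{notation}

\begin{rmk}\label{remarks}
(1) If $\clY$ is a variety with nef canonical class, quantum multiplication by a Hodge class of positive degree raises degrees. Then $\clQ(\clG,\chi)$ has only one block. Normalizing it amounts to setting the coordinate of the unit class equal to zero.

(2) An automorphism $\gamma$ of the field $\bbC$ acts isometrically on $\kk$ through the coefficients. So it acts on F-bundles and on atoms. Since $\clQ(\clG)$ and its grading are defined over $\bbQ$, it takes $A(\clG,\chi)$ to $A(\clG,\gamma\circ\chi)$.
\end{rmk}

\section{Torus actions}
Let $\bbT=\bbC^*$ act on a connected stack $\clW$. The {\em fixed components} $F$ are the components of the zero locus of the generating vector field. We assume that the action on each $F$ has been trivialized, as it will be in all our examples. Then the normal bundle of $F$ has nonzero integer weights. Let $c_F$ be their sum, counted with multiplicity.

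\subsection{Localization}
The two lemmas of this subsection are known for varieties. We follow the proofs given there, keeping track of the sectors.

Let $\lambda$ be the equivariant parameter. Choose an isomorphism $H^*_\bbT(I\clW)\simeq H(\clW)[\lambda]$ compatible with degrees and Hodge structures. Fix an integral ample class $\omega$ and specialize $Q^d=y^{\omega\cdot d}$. The equivariant quantum product has coefficients in $\bbC[\lambda][[y,\tau]]$. It gives operators $\nabla_{\tau^i}$ as before, and
\[
\bbE=z\partial_z+\lambda\partial_\lambda-z^{-1}E\star+\Gr,
\]
where $E$ is formed with $c_1^\bbT(\clW)$. The fundamental solution $L$ is defined by
\[
(La,b)=(a,b)+\sum_{d,k}\frac{Q^d}{k!}\Big\langle a,\tau,\dots,\tau,\frac{b}{z-\psi}\Big\rangle_{0,k+2,d}.
\]
It satisfies
\begin{equation}\label{fund}
L\,\nabla_{\tau^i}=\partial_{\tau^i}\,L,\qquad
L\,\bbE=\big(z\partial_z+\lambda\partial_\lambda-z^{-1}c_1^\bbT(\clW)+\Gr\big)L .
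\end{equation}
By virtual localization \cite{GP} its coefficients are rational in $\lambda$ and $z$. We denote by $L_F$ the fundamental solution of $F$.

Over each component of $IF$ we split the normal bundle formally into lines. Each line has a weight $w$, an age $f\in[0,1)$, and an equivariant Chern root $x=\delta+w\lambda$. Unlabelled sums and products below run over these lines.

\begin{lem}\label{shift}
There are rational numbers $a_F$ with the following property. Let $\clS$ be the operator on $\bigoplus_FH(F)\otimes\bbC(\lambda,z)$ given by
\[
\clS|_F=y^{a_F}\prod\frac{\prod_{c\le0}(x+(c-f)z)}{\prod_{c\le-w}(x+(c-f)z)}\;e^{-z\partial_\lambda}.
\]
Put $\bbS=L^{-1}\clS L$. Then $\bbS^{\pm1}=A_\pm e^{\mp z\partial_\lambda}$, where the entries of the matrices $A_\pm$ lie in $\bbC[\lambda,z][[y,\tau]]$ up to a fixed power of $y$.
\end{lem}
\begin{pf}
We follow \cite[Section 3]{Iri1}. Let $\clE=[(\clW\times(\bbC^2\setminus0))/\bbT]\to\bbP^1$. It carries an action of $\bbT\times\bbC^*$. The second factor has parameter $z$, rotates $\bbP^1$, and acts trivially on the fiber over $0$. The equivariant cohomologies of the fibers over $0$ and $\infty$ are identified by the shift $\lambda\mapsto\lambda-z$, and $\tau$ extends to a class on $I\clE$. Consider the genus $0$ invariants of $\clE$ in section classes, with one insertion from each of these two fibers and any number of insertions of $\tau$. They define an operator $A_+e^{-z\partial_\lambda}$. The moduli stacks are proper, so $A_+$ has the stated form.

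A fixed stable map consists of a section together with a map, possibly empty, into each of the two fibers. The section is a constant section of some $F\times\bbP^1$, with stack structure only over $0$ and $\infty$. Such sections are parametrized by the rigidified inertia stack of $F$. The two vertical parts contribute $L$ and its adjoint, which is $L^{-1}$. The numerical factors due to automorphisms are the same as for $\clW\times\bbP^1$, where the computation gives this unitarity of $L$.

What remains is the degree $y^{a_F}$ of the section and the cohomology of the normal bundle along it. A line of weight $w$ and age $f$ gives a line bundle of degree $-w$ on the section. In a coordinate $u$ at $0$ its monomial sections are $u^{f+k}$, of weight $x-(f+k)z$. Apart from the Euler class which enters the pairing on $F$, it therefore contributes
\[
\prod_{0\le k<-w}(x-(f+k)z)^{-1}\quad\text{if }w<0,\qquad
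\prod_{-w\le k<0}(x-(f+k)z)\quad\text{if }w>0.
\]
After the shift $x\mapsto x-wz$ this is the factor in $\clS$. The inverse action gives $\clS^{-1}$ up to a power of $y$, and hence the statement for $A_-$.
\end{pf}

Choose complex logarithms of the weights. Put
\begin{gather*}
\varphi_F=c_F(\lambda\log\lambda-\lambda),\qquad h_F=\sum\delta\log(w\lambda),\qquad
\kappa_F=\sum\Big(x\log\Big(1+\frac{\delta}{w\lambda}\Big)-\delta\Big),\\
\Delta'_F=e^{\kappa_F/z}\prod x^{\frac12-f}\exp\Big(\sum_{m\ge2}\frac{B_m(f)}{m(m-1)}\Big(\frac zx\Big)^{m-1}\Big),\qquad
\Delta_F=e^{(\varphi_F+h_F)/z}\Delta_F' .
\end{gather*}
The classes $h_F$ and $\kappa_F$ come from $H^2(F)$ and $H^{\ge4}(F)$. Up to a factor $e^{\mathrm{const}\cdot\lambda/z}$ and a factor independent of $\lambda$, the operator $\Delta_F$ is the Stirling expansion of $\prod z^{x/z}\Gamma(1-f+x/z)$. Hence, for some $k_F\in\kk^*$,
\begin{equation}\label{gamma1}
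\clS|_F=k_F\,\Delta_F\,e^{-z\partial_\lambda}\Delta_F^{-1}.
\end{equation}
The total degree operator takes $\log\Delta_F$ to $\sum(x/z+\frac12-f)$. On $H(F)$ we have $\Gr_\clW=\Gr_F+\sum(f-\frac12)$. Hence also
\begin{equation}\label{gamma2}
\Delta_F^{-1}\Big(z\partial_z+\lambda\partial_\lambda-\frac{c_1^\bbT(\clW)}z+\Gr_\clW\Big)\Delta_F
=z\partial_z+\lambda\partial_\lambda-\frac{c_1(F)}z+\Gr_F .
\end{equation}

\begin{lem}\label{factor}
Let $\Lambda=\bbC[\lambda^{\pm1/m}][[y,\tau]]$ with $m$ sufficiently divisible, and put $Q_F^d=y^{\omega\cdot d}e^{-h_F\cdot d}$. There are $\sigma_F\in H^{(0)}(F)\otimes\Lambda$ and a level preserving isomorphism
\[
R=\textstyle\bigoplus_FR_F:\ H(\clW)\otimes\Lambda[[z]]\longrightarrow\bigoplus_FH(F)\otimes\Lambda[[z]]
\]
such that $\sigma_F=-\kappa_F$ at $y=\tau=0$ and, after Laurent expansion at $z=0$,
\[
L|_F=\Delta_F'\,L_F(Q_F,\sigma_F)\,R_F .
\]
\end{lem}
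\begin{pf}
For the moment let $\tau$ range over all of $H(\clW)$. We compute the restriction to $F$ of the $J$-function $zL1$ by localization, as in \cite{Brown}, \cite{FL}, \cite[Section 4]{Iri2}. Let $t(-z)$ be the sum of $\tau|_F$ and the contributions of the fixed maps whose distinguished marking lies on a component moved by $\bbT$. There the cotangent line has nonzero weight, so $t$ is regular at $z=0$.

For every other fixed map, the distinguished marking lies on a maximal connected subcurve mapping to $F$. Each of its other special points is a marking, or a node with nonzero smoothing weight. Summing over what is attached at such a point gives the insertion $t(\psi)$. At a twisted node the order of the stabilizer cancels between the smoothing factor and the gluing, as in \cite{CCIT2}. Thus $zL1|_F$ is the point with input $t$ on Givental's cone of $F$, twisted by the inverse equivariant Euler class of the normal bundle.

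By Tseng's quantum Riemann-Roch theorem (\cite{Ts}, \cite[Theorem 4.1]{CCIT1}) and the divisor equation, this cone is the image under $\Delta_F'$ of the untwisted cone of $F$ with Novikov variable $Q_F$. The tangent spaces of the untwisted cone are the spaces $L_F(Q_F,\sigma)H(F)[[z]]$. The columns of $L|_F$ are the $\tau$-derivatives of $zL1|_F$, so they are tangent vectors. This defines $\sigma_F$ and $R_F$. By homogeneity their coefficients lie in $\Lambda$.

At $y=\tau=0$ we have $L=1$. So there $\sigma_F=-\kappa_F$, and $R$ is the restriction to the fixed locus followed by an invertible power series in $z$. Hence $R$ is invertible. The whole construction is equivariant for the Hodge group, which gives the statements about levels when $\tau\in H^{(0)}(\clW)$.
\end{pf}

\subsection{The weight formula}
\begin{thm}\label{weight}
We have $\sum_Fc_F\At(F)=0$.
\end{thm}
\begin{pf}
Let $\sfD$ be the closed polydisc $|\lambda|\le1$, $|\tau^i|\le|y|$. Let $\sfD_1\subset\sfD$ be the part where $|\lambda-1|<1$. The operators $z\nabla_{\tau^i}$, $z\bbE$ and $\bbS^{\pm1}$ act on $H(\clW)\otimes\clO_\sfD[[z]]$. The elements of $\Lambda$ are analytic functions of norm at most $1$ on $\sfD_1$.

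{\em Step 1: the situation over $\sfD_1$.} Lemma \ref{factor} gives maps $(Q_F,\sigma_F):\sfD_1\to M_F$. Let $(\clH_F,\nabla^F)$ be the pullback of $\clQ(F)$, with $d(\varphi_F/z)$ subtracted from its connection. The matrix $e^{-(\varphi_F+h_F)/z}L_F$ carries $\nabla^F$ to the trivial connection in the directions $\tau$ and $\lambda$. It carries $\nabla^F_{z\partial_z}$ to $z\partial_z-c_1(F)/z+\Gr_F$. By (\ref{fund}), (\ref{gamma1}) and (\ref{gamma2}), conjugation by $R$ therefore has the following effect on the summand $\clH_F$:
\begin{equation}\label{dict}
\nabla_{\tau^i}\mapsto\nabla^F_{\tau^i},\qquad
\bbE\mapsto\nabla^F_{z\partial_z}+\lambda\nabla^F_{\lambda},\qquad
\bbS\mapsto k_F\exp(-z\nabla^F_\lambda).
\end{equation}
Modulo $z$ we have $z\nabla_\lambda^F=-c_F\log\lambda+(\partial_\lambda\sigma_F-\partial_\lambda h_F)\star$. The last operator has entries in $\Lambda$ and is nilpotent at $y=\tau=0$. So the exponential converges. Moreover there is $\rho<1$ such that, everywhere on $\sfD_1$, each eigenvalue of $\bbS$ on $\clH_F/z\clH_F$ has the form
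\begin{equation}\label{eigen}
k_F\lambda^{c_F}(1+\epsilon),\qquad|\epsilon|\le\rho .
\end{equation}

The $\tau$-directions act modulo $z$ through an algebra of dimension $\dim H^{(0)}(\clW)=\sum_F\dim H^{(0)}(F)$. This must be the full product of the algebras $H^{(0)}(F)$. Hence the $\tau$-directions alone separate all the blocks of all the $\clH_F$, and $\At(\clH_F)=\At(F)$ by Lemma \ref{pullback}.

{\em Step 2: continuation across $\sfD$.} Let $\Sigma\to\sfD^\circ$ be the finite \'etale cover formed by the joint eigenvalues of the $\phi_i\star$, over the open set where their number is maximal. Let $\Sigma'$ be a connected component. By Lemma \ref{split} the generalized eigenspaces lift to a locally free $\clO_{\Sigma'}[[z]]$-module $\clH'$ which is stable under the $z\nabla_{\tau^i}$. Since $\Sigma'$ is connected and has points over $\sfD_1$, an analytic identity holds on $\Sigma'$ as soon as it holds over $\sfD_1$. In this way we see that $z\bbE$ and $\bbS$ preserve $\clH'$, and that $\bbS$ has a single eigenvalue $s\in\clO(\Sigma')^*$ modulo $z$. Put
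\[
\tilde s=s\cdot\exp\Big(\sum_{k\ge1}\frac{(-z)^k}{(k+1)!}\,\partial_\lambda^k\log s\Big)\in\clO(\Sigma')[[z]].
\]
The operator $\tilde s^{-1}\bbS$ is unipotent modulo $z$, so its logarithm converges $z$-adically. Let $\nabla'_{\tau^i}$ and $\bbE'$ be obtained from $\nabla_{\tau^i}$ and $\bbE$ by removing the traces of their polar parts on $\clH'$. Define
\[
z\nabla'_\lambda=-\log(\tilde s^{-1}\bbS),\qquad \nabla'_{z\partial_z}=\bbE'-\lambda\nabla'_\lambda .
\]

Over $\sfD_1$ the module $\clH'$ is locally a block of some $\clH_F$. Write $z\nabla^F_\lambda=D+\theta$ on this block, with $D$ normalized and $\theta$ a function. Then $s=k_Fe^{-\theta}$, and
\[
k_F\exp(-D-\theta)=k_F\exp\Big(-\frac1z\int_{\lambda-z}^\lambda\theta\,d\lambda\Big)\exp(-D)=\tilde s\exp(-D).
\]
By (\ref{dict}), $\nabla'$ is therefore the normalized connection of the block. The Leibniz rule and flatness are analytic identities, so $(\clH',\nabla')$ is an F-bundle on all of $\Sigma'$. It follows that all the blocks of the $\clH_F$ which belong to $\Sigma'$ have the same atom. Let $m_F$ be the number of such blocks in $\clH_F$. It remains to prove that $k=\sum_Fc_Fm_F$ is zero.

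{\em Step 3: the degree count.} By Lemma \ref{shift}, $s$ and $s^{-1}$ are integral over the normal ring $\clO(\sfD)$. So the norm of $s$ from $\Sigma'$ to $\sfD^\circ$ extends to a unit on $\sfD$. A unit on a closed polydisc is a constant times $1+g$, where $g$ has supremum norm less than $1$. Comparing with (\ref{eigen}), we find $\rho'<1$ such that $|\lambda_1^k-\lambda_2^k|\le\rho'$ for any two points of $\sfD_1\cap\sfD^\circ$. If $k\ne0$ the left side is $|\lambda_1-\lambda_2|$, which comes arbitrarily close to $1$. Hence $k=0$.
\end{pf}

\subsection{Additivity}
Let $\clG\to\clX$ be a $\mu_N$-banded gerbe over a stack. Let $V$ be a vector bundle of rank $r$ on $\clG$ on which $\mu_N$ acts by scalars with weight one. Then $\bbP(V)$ descends to a Severi-Brauer bundle $P\to\clX$. The complement of the zero section in $V$ is a torsor over $P$ under $\bbG_m/\mu_N$. Adding its section at infinity we obtain a stack $\overline V=V\cup P$, smooth over $\clX$. Scalar multiplication on $\overline V$ has two fixed components: $\clG$, with $c=r$, and $P$, with $c=-N$.

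\begin{cor}\label{formulas}\hfill
\begin{enumerate}[(i)]
\item We have $N\At(P)=r\At(\clG)$. In particular $\At$ takes the value $r\At(\clX)$ on a projective bundle with fiber $\bbP^{r-1}$, and on the gerbe of $r$-th roots of a line bundle.
\item If $\clZ\subset\clX$ is smooth of codimension $r$, then $\At(\Bl_\clZ\clX)=\At(\clX)+(r-1)\At(\clZ)$.
\item The $r$-th root stack $\clX_{D,r}$ along a smooth divisor $D$ satisfies $\At(\clX_{D,r})=\At(\clX)+(r-1)\At(D)$.
\end{enumerate}
\end{cor}
\begin{pf}
For (i) apply Theorem \ref{weight} to $\overline V$. The two special cases are those where the band is trivial and where $V$ is a line bundle. For (ii) use $\Bl_{\clZ\times0}(\clX\times\bbP^1)$. Its fixed components are $\Bl_\clZ\clX$, $\clX$ and $\clZ$, with $c=1$, $-1$ and $1-r$. For (iii) let $\bbT$ act on $\bbP^1$ with weight $r$, and take the $r$-th root of $\Bl_{D\times0}(\clX\times\bbP^1)$ along the strict transform of $D\times\bbP^1$. The fixed components are $\clX$, $\clX_{D,r}$ and a root gerbe over $D$, with $c=r$, $-r$ and $r-1$.
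\end{pf}

For varieties, (ii) and the projective bundle formula also follow from the more precise results of \cite{Iri2} and \cite{IK}. By Bittner's theorem \cite{Bit}, the Grothendieck group of varieties is generated by smooth projective varieties, subject to the relations $[\Bl_ZX]-[E]=[X]-[Z]$ with $E$ the exceptional divisor. So $\At$ and $\At_n$ extend additively to all varieties, and they do not change under multiplication by $\mathbb A^1$.

\begin{lem}\label{snc}
Let $U$ be a variety which is the complement of a simple normal crossing divisor $\bigcup D_i$ in an orbifold $\clX$. Then $\At(U)=\sum_I(-1)^{|I|}\At(D_I)$, where $D_I=\bigcap_{i\in I}D_i$ and $D_\emptyset=\clX$.
\end{lem}
\begin{pf}
If $\clX$ is a variety this is additivity. We use the destackification theorem of Bergh and Rydh \cite{BR}. It gives a sequence of root constructions along boundary components, and of blowups along smooth centers in the boundary having normal crossings with it, which turns $\clX$ into an iterated root stack of a smooth variety along its boundary components. It thus suffices to show that these operations preserve the alternating sum.

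By Corollary \ref{formulas}, blowing up a connected center $\clZ$ changes the sum by $-\sum_I(-1)^{|I|}\At(\clZ\cap D_I)$. This is zero because $\clZ$ lies in some $D_i$. Taking a root along $D_1$ preserves each difference $\At(D_I)-\At(D_I\cap D_1)$ with $1\notin I$.
\end{pf}

\section{Severi-Brauer bundles}
In this section we fix $n\geq1$ and compute $\At_n$ for certain varieties fibered over an $n$-fold. A {\em twisted Grassmannian bundle} is a bundle of Grassmannians associated with a Severi-Brauer bundle.

\begin{lem}\label{boundary}
Let $\clY$ be an orbifold of dimension at most $n$, and let $Y\subset\clY$ be a dense open subvariety. Let $\clF\to\clY$ be a twisted Grassmannian bundle, or an \'etale locally trivial bundle with fiber $\bbP^{r-1}\times\bbP^{r-1}$. Then $\At_n(\clF|_Y)=\At_n(\clF)$. Both vanish if $\dim\clY<n$.
\end{lem}
\begin{pf}
Consider such a bundle $\clF$ over a stack $\clZ$ of dimension less than $n$. The map $I\clF\to I\clZ$ is smooth and projective, and its fibers are disjoint unions of products of Grassmannians. So $H(\clF)$ is a sum of Tate twists of summands of the cohomology of finite covers of $I\clZ$. Hence $\At_n(\clF)=0$.

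Now blow up $\clY$ along smooth centers outside $Y$ until the boundary has simple normal crossings. By the first paragraph and Corollary \ref{formulas}, this does not change $\At_n(\clF)$. Lemma \ref{snc} then applies, and its boundary terms vanish.
\end{pf}

\begin{lem}\label{SB}
Let $\clG\to\clY$ be a $\mu_N$-banded gerbe over an orbifold of dimension $n$ with $h^{n,0}>0$. Let $P$ be a Severi-Brauer bundle of degree $r$ over a dense open subvariety $Y$, whose Brauer class is that of $\clG$ up to sign. Then
\[
\frac1r\At_n(P)=\frac1N\sum_\chi A(\clG,\chi).
\]
\end{lem}
\begin{pf}
By Lemma \ref{models}, $\clG$ carries a vector bundle of weight one and some rank $r'>0$. Let $P'\to\clY$ be its Severi-Brauer bundle. The formula holds for $P'|_Y$ by Corollary \ref{formulas}(i) and Lemmas \ref{principal} and \ref{boundary}. The product $P\times_YP'|_Y$ is a Zariski locally trivial projective bundle over each of its factors. So $r'\At_n(P)=r\At_n(P'|_Y)$.
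\end{pf}

\begin{prop}\label{unitary}
Let $Y$ be a smooth variety of dimension $n$ with a free involution $\iota$. Assume that the geometric genus of $Y$ is positive and that of $Y/\iota$ is zero. Let $P\to Y$ be a Severi-Brauer bundle of degree $N$ whose class satisfies $\iota^*\alpha=-\alpha$. Let $\iota$ act on $P\times_Y\iota^*P$ by exchanging the factors. Then, after replacing $Y$ by any sufficiently small invariant dense open subset,
\[
\At_n\big((P\times_Y\iota^*P)/\iota\big)=\frac N2\big(\At_n(P)-\At_n(Y)\big).
\]
\end{prop}
\begin{pf}
By Lemma \ref{models} there are an orbifold model $\clY$ on which $\iota$ acts, a $\mu_N$-banded gerbe $\clG\to\clY$, and a weight one bundle $V$ of rank $N$ whose Severi-Brauer bundle $\overline P$ extends $P$. Put $\clG_2=\clG\times_\clY\iota^*\clG$ and $\clD=[\clG_2/\iota]$.

Let $\bbT$ act diagonally on $[(\overline V\times_\clY\iota^*\overline V)/\iota]$. The fixed components are
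\[
\clD,\qquad \overline P\times_\clY\iota^*\clG,\qquad[(\overline P\times_\clY\iota^*\overline P)/\iota],
\]
with $c=2N$, $0$ and $-2N$. By Theorem \ref{weight}, and by Lemma \ref{boundary} applied over $[\clY/\iota]$, the left side of the formula equals $\At_n(\clD)$. We claim that
\begin{equation}\label{free}
\At_n(\clD)=\frac12\sum_{\chi\ne\chi'}A\big(\clG_2,(\chi,\chi')\big).
\end{equation}

Write $H(\clD)=H(\clG_2)^\iota\oplus H'$, where $H'$ comes from the sectors with nontrivial image in $\bbZ/2$. Let $M'\subset M_\clD$ be the locus where $\tau\in H(\clG_2)^\iota$. An \'etale double cover of a genus $0$ twisted curve has nontrivial monodromy at an even number of markings, and it is trivial if this number is zero. Hence $\clQ(\clD)|_{M'}$ is the direct sum of an F-bundle with fiber $H'$ and the invariant part of the pullback of $\clQ(\clG_2)$. For $\chi\ne\chi'$ the class $e=e_{(\chi,\chi')}+e_{(\chi',\chi)}$ is an idempotent for $\star$ along $M'$. In the invariant part it cuts out a copy of the pullback of $\clQ(\clG_2,(\chi,\chi'))$.

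We check that $e\star H'=0$. The rank of a projector is constant, so we may use the Chen-Ruan product. An element $a\in\mu_N^2$ acts trivially on tangent spaces. So multiplication by its class is induced by the translation $g\mapsto ag$ of the stabilizers. If $g$ has nontrivial image in $\bbZ/2$, then $ag$ is conjugate to $ga=\iota(a)g$. Thus only $\iota$-invariant characters of $\mu_N^2$ occur in $H'$, as required.

Near a point of $M'$, Lemma \ref{split} now gives a summand of $\clQ(\clD)$ whose restriction to $M'$ is the pullback of $\clQ(\clG_2,(\chi,\chi'))$. The tangent directions in $e\star H^{(0)}(\clD)$ lie in $M'$, so the Higgs field of this restriction has full rank. By two applications of Lemma \ref{pullback}, the summand has the same atoms as $\clQ(\clG_2,(\chi,\chi'))$.

These summands contain all of $H^{(n)}(\clD)$. Indeed, the sectors in $H'$ have dimension less than $n$. Also $\iota$ acts on $H^{n,0}(\clY)$, and hence on $H^{(n)}(\clY)$, by $-1$, so that $e_{(\chi,\chi)}H^{(n)}(\clG_2)$ has no invariants. This proves (\ref{free}).

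Let $\clG_+$ be the gerbe induced from $\clG_2$ by the product $\mu_N^2\to\mu_N$. Its Brauer class is $\alpha+\iota^*\alpha=0$, so it is a root gerbe. Moreover $\clG_2\simeq\clG\times_\clY\clG_+$. By Corollary \ref{formulas}(i), the sum of $A(\clG_2,(\chi,\chi'))$ over all pairs is $N\At_n(\clG)=N\At_n(P)$. By Theorem \ref{decomp}, the sum over the pairs with $\chi=\chi'$ is $\At_n(\clG_+)=N\At_n(Y)$. Substituting in (\ref{free}) gives the result.
\end{pf}

\section{Curves of genus one}\label{curves}
Let $C$ be a smooth projective geometrically connected curve of genus one over $K=\bbC(B)$. Let $\clL$ be a line bundle of degree $N\ge2$ on $C$, and put $n=\dim B+1$.

\subsection{Picard gerbes}
Put $C^{(a)}=\Pic^a_{C/K}$. The Picard stack is a $\bbG_m$-gerbe over $C^{(a)}$, whose class we denote by $\beta_a\in\Br(C^{(a)})$. The class $\alpha$ of the introduction is $\beta_0$.

For $a>0$ the symmetric power $S_a$ of $C$ is a Severi-Brauer bundle of degree $a$ over $C^{(a)}$, with class $\beta_a$. Tensoring with $\clL$ identifies $(C^{(a)},\beta_a)$ with $(C^{(a+N)},\beta_{a+N})$. In particular $N\beta_a=0$. Dualizing identifies $(C^{(a)},\beta_a)$ with $(C^{(-a)},-\beta_{-a})$.

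\begin{lem}\label{iterate}
Let $k\ge1$. Then $C^{(k)}$ has a line bundle of degree $N$. For every $a$ there is an isomorphism $C^{(ka)}\simeq(C^{(k)})^{(a)}$ under which $\beta_a(C^{(k)})=k\beta_{ka}(C)$. Moreover the smooth projective models over $\bbC$ of all the $C^{(k)}$ have the same $h^{n,0}$.
\end{lem}
\begin{pf}
Let $\clP$ be the universal line bundle of degree $k$ over the Picard stack. To a line bundle $A$ of degree $ka$ on $C$ associate
\[
\langle\clP,A\rangle\otimes(\det R\Gamma(C,\clP))^{-a},
\]
where the first factor is the Deligne pairing. Scalar automorphisms of $\clP$ act with weight $ka-ak=0$, so this descends to a line bundle on $C^{(k)}$. Scalar automorphisms of $A$ act with weight $k$.

Over $\overline K$ we may normalize $\clP$ at a point of $C$. Then the first factor has degree $0$ and $\det R\Gamma(C,\clP)$ has degree $-1$. By autoduality, the induced map $C^{(ka)}\to(C^{(k)})^{(a)}$ is an isomorphism. We have lifted it to a morphism of $\bbG_m$-gerbes of weight $k$, which proves the formula for the classes. Taking $A=\clL^k$ gives a line bundle of degree $N$.

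The map $C\to C^{(k)}$, $t\mapsto\clO(kt)$, is finite and \'etale, and it induces an isomorphism on regular differentials. So a holomorphic $n$-form on a model of $C$ is the pullback of a rational form on a model of $C^{(k)}$. The latter is a multiple of the trace of the former, so it is holomorphic. Thus pullback is bijective on $H^{n,0}$.
\end{pf}

\subsection{Extensions of line bundles}
We spread $C$ and $\clL$ out over a small dense open subset $U\subset B$, and regard the spaces $C^{(a)}$ and $S_a$ as complex varieties over $U$, with $S_0=U$. Use $\clL$ to view $S_N$ as a bundle over $C^{(0)}$. Let $\iota=-1$, let $U_2\subset C^{(0)}$ be the $2$-torsion, and put
\[
Y=C^{(0)}\setminus U_2,\qquad W=(S_N|_Y\times_Y\iota^*S_N|_Y)/\iota .
\]

\begin{prop}\label{pairs}
For $U$ sufficiently small,
\[
\At_n(W)=\sum_{i=1}^{N-1}(2N-3i)\At_n(S_i).
\]
\end{prop}
\begin{pf}
We use that, in characteristic $0$, a bijection on geometric points with constructible graph preserves classes in the Grothendieck group.

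Let $\Pi$ be the space of pairs $(G,\epsilon)$ on the fibers of $C\to U$. Here $G$ is an effective divisor of degree at most $N-1$, and $\epsilon$ is a nonsplit extension, up to scalar,
\[
0\to\clL^{-1}(G)\to V\to\clL(-G)\to0 .
\]
Then $[\Pi]=\sum_{i=0}^{N-1}[\bbP^{2N-2i-1}][S_i]$.

Suppose $V$ is unstable. It has a unique line subbundle of positive degree, and this is a lift of $\clL(-G-D)$ for a nonzero effective divisor $D$. The divisor $H=G+D$ has degree $i\le N-1$. The extension classes for which $\clL(-H)$ lifts form the kernel of
\[
H^1(\clL^{-2}(2G))\to H^1(\clL^{-2}(2G+D)),
\]
which is $H^0(\clL^{-2}(2G+D)|_D)$. The lift is a subbundle exactly when the class generates this sheaf. The inverse of such a generator is a generator of $\clL^2(-H-G)|_D$. This is the same as a section of $\clL^2(-H)|_H$ with zero scheme $G$. So the unstable pairs with given $H$ are parametrized by $\bbP H^0(\clL^2(-H)|_H)$. The semistable locus therefore has class
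\begin{equation}\label{thad}
[\Pi^{ss}]=\sum_{i=0}^{N-1}\big([\bbP^{2N-2i-1}]-[\bbP^{i-1}]\big)[S_i].
\end{equation}
This is the genus one form of Thaddeus's formula \cite{Th}.

The geometric points of $\Pi^{ss}$ are the isomorphism classes of pairs $(V,s)$. Here $V$ is semistable of rank $2$ with trivial determinant, and $s:\clL^{-1}\to V$ does not factor through a line subbundle of degree $0$. By Atiyah's classification there are three cases, each involving a line bundle $A$ of degree $0$.
\begin{enumerate}
\item $V=A\oplus A^{-1}$ with $A^2\not\simeq\clO$. Both components of $s$ are nonzero, and each is defined up to a scalar. These pairs are parametrized by $W$.
\item $V=A\oplus A$ with $A^2\simeq\clO$. The pair is a two-dimensional subspace of $H^0(A\otimes\clL)$. We get a twisted Grassmannian bundle over $U_2$.
\item $V$ is the nonsplit self-extension of $A$, with $A^2\simeq\clO$. Then $s$ has nonzero image $\bar s\in H^0(A\otimes\clL)$. The pairs with given line $\langle\bar s\rangle$ form a torsor under $H^0(A\otimes\clL)/\langle\bar s\rangle$. We get a bundle of affine spaces over $S_N|_{U_2}$.
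\end{enumerate}
Since $\dim U=\dim U_2=n-1$, Lemmas \ref{models} and \ref{boundary} show that, for $U$ small, $\At_n$ vanishes on $S_0$ and on the last two loci. Now apply $\At_n$ to (\ref{thad}).
\end{pf}

\section{Duality for genus one fibrations}
Let $X\to B$ be a surjective morphism of smooth projective varieties whose generic fiber is the curve $C$ of Section \ref{curves}. We assume $h^{n,0}(X)>0$.

\subsection{The cuspidal relation}
\begin{notation}
For each $a\in\bbZ/N$ choose an orbifold model $\clY_a$ of $C^{(a)}$ and a $\mu_N$-banded gerbe $\clG_a\to\clY_a$ with generic Brauer class $\beta_a$. These exist by Lemma \ref{models}, and any choice is allowed. Let $\chi:\mu_N\to\bbC^*$ be the inclusion. For $a,b\in\bbZ/N$ put
\[
A(a,b)=A(\clG_a,\chi^b).
\]
This is defined by Lemmas \ref{principal} and \ref{iterate}. By Lemma \ref{boundary}, $A(a,0)=A(X^{(a)})$ for any smooth projective model $X^{(a)}$ of $C^{(a)}$.
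\end{notation}

\begin{thm}\label{siegel}
For every $N\ge2$ and every $k\in\bbZ/N$,
\[
\sum_{\substack{a,b\in\bbZ/N\\ \gcd(a,b,N)=1}}B_2\Big(\frac aN\Big)A(ka,kb)=0 .
\]
\end{thm}
\begin{pf}
Put $e(a)=\frac1N\sum_bA(a,b)$. By Lemma \ref{SB} we have $\At_n(S_i)=i\,e(i)$ for $i>0$. The same lemma shows that $e(a)$ depends only on $C^{(a)}$ and $\pm\beta_a$, so that $e(-a)=e(a)$.

The quotient $Y/\iota$ is ruled, so Proposition \ref{unitary} applies to $W$. Together with Proposition \ref{pairs} it gives
\[
\frac N2\big(Ne(0)-A(0,0)\big)=\sum_{i=1}^{N-1}(2N-3i)\,i\,e(i).
\]
The average of the coefficients at $i$ and $N-i$ is $-3N^2B_2(i/N)$, and $B_2(0)=\frac16$. So the identity reads $\sum_{a,b}B_2(a/N)A(a,b)=\frac16A(0,0)$.

We may apply this to the curve $C^{(k)}$. By Lemma \ref{iterate} we can take for its $a$-th gerbe the one induced from $\clG_{ka}$ by the $k$-th power map of $\mu_N$. By Theorem \ref{decomp} we obtain
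\begin{equation}\label{allpairs}
\sum_{a,b\in\bbZ/N}B_2\Big(\frac aN\Big)A(ka,kb)=\frac16A(0,0).
\end{equation}

Let $d$ divide $N$, and replace $k$ by $kd$ in (\ref{allpairs}). For $a'\in d\bbZ/N\bbZ$ we have the distribution relation $\sum_{da=a'}B_2(a/N)=\frac1dB_2(a'/N)$. Also each $b'\in d\bbZ/N\bbZ$ has $d$ preimages under multiplication by $d$. Hence (\ref{allpairs}) remains true when the sum is restricted to the pairs with $d\mid a$ and $d\mid b$. Multiply by the M\"obius function of $d$ and sum over $d$. The right side cancels because $N\ge2$.
\end{pf}

\begin{rmk}
The pairs $(a,b)$ with $\gcd(a,b,N)=1$, taken modulo sign and $b\mapsto b+a$, index the cusps of $X_1(N)$. The orders of Siegel units at the cusps are given by $B_2$, see \cite{KL}. So Theorem \ref{siegel} says that the divisors of these units vanish when each cusp is replaced by the atom of the corresponding geometry, as one expects from \cite{Sch}.
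\end{rmk}

\subsection{The duality theorem}
\begin{thm}\label{main}
Let $X$ be a smooth complex projective variety of dimension $n$ with $h^{n,0}(X)>0$. Let $X\to B$ be a genus one fibration whose generic fiber has a line bundle of prime power degree $N$. Then $A(a,b)$ depends only on $\gcd(a,b,N)$.

In particular, let $\clG$ be any $\mu_N$-banded gerbe with generic Brauer class $\alpha$ over any orbifold model of the Jacobian fibration. Then
\[
A(\clG,\chi^j)=A(X^{(j)})\qquad\text{for all }j\in\bbZ/N.
\]
That is, the normalized principal factors of the quantum connections of $\clG$ and of $\coprod_jX^{(j)}$ are analytic continuations of one another.
\end{thm}
\begin{pf}
Let $N$ be a power of $p$. Call $(a,b)$ primitive if $\gcd(a,b,N)=1$. Fix $j\in\bbZ/N$. Add the relations of Theorem \ref{siegel} for $k=ju$, with $u\in(\bbZ/N)^*$. This gives
\[
\sum_{(a,b)\text{ primitive}}c(a)A(ja,jb)=0,\qquad c(a)=\sum_{u\in(\bbZ/N)^*}B_2\Big(\frac{ua}N\Big).
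\]
Clearly $c(0)>0$. Suppose $a$ has additive order $p^s>1$. Since $\sum_{v\in\bbZ/m}B_2(v/m)=\frac1{6m}$, the number $c(a)$ is a positive multiple of
\[
\sum_{v\in(\bbZ/p^s)^*}B_2\Big(\frac v{p^s}\Big)=\frac1{6p^s}-\frac1{6p^{s-1}}<0 .
\]

Distinct atoms are linearly independent, so every atom which occurs with a negative coefficient also occurs with a positive one. Therefore each $A(ja,jb)$ with $(a,b)$ primitive equals $A(0,ju)$ for some unit $u$. In particular $A(j,0)=A(0,ju)$ for some unit $u$.

Now let $v$ be any unit. Choose an automorphism of $\bbC$ which acts on $\mu_N$ by the $v$-th power. By Remark \ref{remarks}(2) it fixes $A(j,0)$ and takes $A(0,ju)$ to $A(0,juv)$. So $A(0,ju)=A(j,0)$ for every unit $u$. Hence $A(ja,jb)=A(j,0)$ for every primitive pair $(a,b)$. Every pair in $(\bbZ/N)^2$ is a primitive pair multiplied by its greatest common divisor with $N$, and the theorem follows.
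\end{pf}

\begin{cor}\label{nef}
In the situation of Theorem \ref{main}, assume that $K_X$ is nef. Then the whole normalized quantum connection of $X$ is an analytic continuation of each of the following, also normalized.
\begin{enumerate}[(i)]
\item The principal factor of $\clQ(\clG,\chi)$. If $\clG$ lies over a variety with nef canonical class, this factor is all of $\clQ(\clG,\chi)$.
\item The quantum connection of any smooth projective $X'\to B$ with nef canonical class whose generic fiber is derived equivalent to $C$ over $\bbC(B)$.
\end{enumerate}
\end{cor}
\begin{pf}
By \cite{AKW}, the generic fiber of $X'$ is $C^{(k)}$ for some $k$ which can be chosen prime to $N$. Apply Theorem \ref{main} and Remark \ref{remarks}(1).
\end{pf}

\begin{rmk}
For a Calabi-Yau threefold with $h^{2,0}=0$ the even cohomology is spanned by Hodge classes. So Corollary \ref{nef} concerns the big quantum connection over all even parameters. The Jacobian fibration of such a threefold typically has nodes and no projective crepant resolution. Its twisted theory is then described in \cite{Sch} and \cite{KKSS} by a noncommutative resolution. Theorem \ref{main} shows that the factor dual to $X$ is present in the twisted quantum connection of any projective resolution to which $\alpha$ extends.
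\end{rmk}

\appendix
\section{Some facts about F-bundles and Brauer classes}
The first two lemmas are forms of the spectral decomposition theorem of \cite{HYZZ}.

\begin{lem}\label{split}
Let $\clH$ be a free $\clO_M[[z]]$-module with an operator $D=z\xi+C(z)$, where $\xi$ is a vector field. Suppose $\clH/z\clH=V_1\oplus V_2$, where the summands are stable under $C(0)$ and have no common eigenvalue at any point. Then this decomposition lifts uniquely to a $D$-stable decomposition of $\clH$. If $\clH$ is an F-bundle and $D=z\nabla_\xi$, the summands are F-bundles.
\end{lem}
\begin{pf}
The operator $[C(0),-]$ is invertible on $\Hom(V_1,V_2)\oplus\Hom(V_2,V_1)$. So the off-diagonal part of $D$ can be removed order by order in $z$. For the same reason, a linear map between the two summands which commutes with $D$ is zero, as one sees from its lowest order term. This gives uniqueness.

For the last statement, $\xi$ is nowhere zero unless one summand vanishes. So locally we can take a frame of vector fields $v$ commuting with $\xi$. For these $v$, and for $v=z\partial_z$, the commutator $[D,z\nabla_v]$ preserves the summands. Hence the off-diagonal part of $z\nabla_v$ is linear and commutes with $D$. It therefore vanishes.
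\end{pf}

\begin{lem}\label{pullback}
Let $f:M'\to M$ be a map of connected manifolds, and let $\clH$ be an F-bundle on $M$ whose Higgs field has constant rank. If the Higgs field of $f^*\clH$ has the same rank at some point $x$, then $\At(f^*\clH)=\At(\clH)$.
\end{lem}
\begin{pf}
The kernel of the Higgs field consists of the $\xi$ for which $\nabla_\xi$ preserves $\clH$. It is a subbundle closed under brackets. So near $f(x)$ it is the vertical tangent bundle of a submersion $q$.

On a small polydisc there is a graded frame of $\clH$ which is horizontal along the fibers of $q$. Indeed, one first finds such a frame modulo $z$. Each higher order then requires only a fiberwise primitive of a closed form, and in residue characteristic $0$ this does not require shrinking the polydisc. By flatness the connection matrices in this frame are constant along the fibers. Thus $\clH=q^*\overline\clH$ for an F-bundle $\overline\clH$. The hypothesis says that $q\circ f$ is a submersion at $x$. So both sides equal $\At(\overline\clH)$.
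\end{pf}

\begin{lem}\label{models}
Let $Y$ be a smooth variety and let $\beta\in\Br(Y)$ be killed by $N$.
\begin{enumerate}[(i)]
\item Some orbifold model of $Y$ carries a $\mu_N$-banded gerbe with generic Brauer class $\beta$.
\item Every $\mu_N$-banded gerbe over an orbifold has a nonzero vector bundle of weight one. It is a root gerbe if its generic Brauer class is zero.
\item If $\beta$ is the class of a Severi-Brauer bundle $P$, the model and the gerbe in (i) can be chosen so that $P$ is generically the Severi-Brauer bundle of a vector bundle of weight one. If $Y$ has an involution, we may also require that it extends to the model.
\end{enumerate}
\end{lem}
\begin{pf}
(i) Take a smooth projective compactification of a dense open subset, with simple normal crossing boundary. Form the $N$-th root stack along each boundary component. This kills the residues of $\beta$, so $\beta$ extends by purity, see \cite{Lie}. It lifts to $H^2(\mu_N)$ by the Kummer sequence.

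(ii) An orbifold has a finite flat cover by a smooth projective scheme \cite{KV}. Over that scheme a weight one bundle exists by Gabber's theorem \cite{dJ}, and we push it forward. If the generic Brauer class is zero, there is a reflexive weight one sheaf of rank one. It is a line bundle because the gerbe is smooth, and it exhibits the gerbe as a root gerbe.

(iii) Extend the generic weight one bundle corresponding to $P$ to a coherent sheaf. Principalize its first nonzero Fitting ideal by blowing up the orbifold along smooth centers. The pullback of the sheaf is then locally free modulo torsion. Given an involution, start from an equivariant compactification, and apply functorial principalization to the product of the ideal and its conjugate.
\end{pf}

\end{document}
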